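\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\Dqc}{\mathrm D_{\mathrm{qc}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\gdim}{\operatorname{gdim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\str}{\operatorname{str}}
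\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sEnd}{\mathcal{E}nd}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\title[Noncommutative K3 and abelian surfaces in threefolds]{Noncommutative K3 and abelian surfaces\\in derived categories of threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine, up to birational equivalence, the smooth complex projective
threefolds whose derived category has a Calabi--Yau component of dimension
two. They are the conic bundles over K3 and abelian surfaces. Outside a
curve in the base, the component is the derived category of the base twisted
by an unramified Brauer class of order at most two. The equivalence is global
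when the discriminant contains no rational curve, in particular over an
abelian surface. We also compute the geometric dimension of the Kuznetsov
component of every smooth cubic fourfold.
\end{abstract}
\maketitle

\section{Introduction}\label{secintro}

We work over $\C$, and projective varieties are connected. The bounded
derived category $\Db(Y)$ and its admissible subcategories carry their
standard dg enhancements. Functors, and isomorphisms between them, are
understood in the dg sense. A nonzero admissible subcategory $\cA$ is
\emph{$k$-Calabi--Yau} if its Serre functor is isomorphic to $[k]$. Its
\emph{geometric dimension} $\gdim\cA$ is the least dimension of a smooth
projective variety whose derived category contains $\cA$ as an admissible
subcategory \cite{KuzRat}.

A $k$-Calabi--Yau category has geometric dimension at least $k$
\cite{KuzCY}. For $k=2$ the basic examples are the twisted derived categories
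of K3 and abelian surfaces and their noncommutative deformations \cite{MS}.
The best known deformation is the Kuznetsov component
\[
 \Ku(X)=\langle\cO_X,\cO_X(1),\cO_X(2)\rangle^\perp
\]
of a smooth cubic fourfold $X\subset\PP^5$. Its geometric dimension lies
between two and four.

The cubics for which $\Ku(X)$ is the derived category of a K3 surface, or of
a twisted one, have been characterized by lattice conditions
\cite{Hassett,AT,Huy,BLMNPS}. A surface twisted by a class of order two
embeds in a threefold, namely a Severi--Brauer scheme \cite{Ber}. These
results give upper bounds only. The question whether a given Kuznetsov
component can be embedded in a threefold appears in the problem list
\cite{Problems}. We consider the general problem behind it: which threefolds
have a $2$-Calabi--Yau component, and what can that component be?

On a surface, the Calabi--Yau structure of a component is a section of the
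canonical bundle. It confines the complementary component to a canonical
divisor, as in the work of Kawatani and Okawa \cite{KO}. On a threefold the
complement has full support, so that argument is unavailable. Moreover, no
fibration of the threefold is given, and the component is not assumed to have
a stability condition or the Hochschild homology of a K3 or abelian surface.
Our first result produces the surface.

\begin{theorem}\label{main}
Let $Y$ be a smooth projective threefold and let $\cA\subset\Db(Y)$ be a
$2$-Calabi--Yau admissible subcategory. After a blow-up of $Y$, there is a
morphism $\pi:Y\to S$ with general fibre $\PP^1$ onto a K3 or abelian
surface. There is also a class $\alpha\in\Br(S)$, either zero or equal at the
generic point to the class of the generic fibre of $\pi$, with the following
properties.
\begin{enumerate}
\item Let $W\subset S$ be a curve containing the critical values of $\pi$, and
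let $\cA_W\subset\cA$ consist of the objects supported on $\pi^{-1}(W)$. Then
\[
 \cA/\cA_W\simeq\Db(S\setminus W,\alpha).
\]
\item If the set of critical values contains no rational curve, then
$\cA\simeq\Db(S,\alpha)$.
\end{enumerate}
\end{theorem}

Rational curves are allowed to be singular. The class $\alpha$ satisfies
$2\alpha=0$, and it is part of the assertion that $\alpha$ is unramified
along $W$. The hypothesis of (2) always holds when $S$ is abelian.

\begin{corollary}\label{birational}
A threefold has a smooth projective model with a $2$-Calabi--Yau component if
and only if it is birational to a conic bundle over a K3 or abelian surface.
The $2$-Calabi--Yau components of smooth projective threefolds of positive
irregularity are precisely the categories $\Db(S,\alpha)$ with $S$ an abelian
surface and $2\alpha=0$.
\end{corollary}

For cubic fourfolds no hypothesis on rational curves is needed. Let $N(X)$ be
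the numerical Grothendieck group of $\Ku(X)$, with Euler form $\chi$, and put
\[
 \delta(X)=\inf\{\chi(w,v): v,w\in N(X),\ \chi(v,v)=0,\ \chi(w,v)>0\}.
\]
The infimum of the empty set is $\infty$.

\begin{theorem}\label{cubic}
Every smooth cubic fourfold $X$ satisfies
\[
 \gdim\Ku(X)=\min\{\delta(X)+1,\,4\}.
\]
The category $\Ku(X)$ embeds in the derived category of a smooth projective
threefold if and only if $\Ku(X)\simeq\Db(S,\alpha)$ for a K3 surface $S$ and
a Brauer class with $2\alpha=0$.
\end{theorem}

Call a positive even integer \emph{admissible} if it is not divisible by $4$,
by $9$, or by an odd prime congruent to $2$ modulo $3$. Write $\mathcal C_d$
for the Hassett divisor of discriminant $d$.

\begin{corollary}\label{hassett}
For a very general $X\in\mathcal C_d$,
\[
 \gdim\Ku(X)=
 \begin{cases}
 2&\text{if $d$ is admissible},\\
 3&\text{if $d/4$ is admissible},\\
 4&\text{otherwise}.
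 \end{cases}
\]
\end{corollary}

The value three thus occurs for $d=8,24,56,104,152,168,\ldots$. For $d=18$
and $d=32$ the value is four, although $\Ku(X)$ is then the derived category
of a twisted K3 surface.

Section~\ref{secconics} constructs the conic fibration, in any dimension, by
reading the Calabi--Yau structure as a connection along a foliation
(Proposition~\ref{conics}). Section~\ref{secacyclic} studies the failure of
$\cA$ to be linear over the base of this fibration. The failure is measured
by sheaves on a curve which stay acyclic under every twist of multidegree
zero (Proposition~\ref{rigidity}), and such sheaves are very restricted
(Lemma~\ref{szego}). Section~\ref{secproof} deduces in turn that the base has
trivial canonical bundle, that $\alpha$ is unramified, and that the
equivalence is global in the linear case. Section~\ref{seccubic} treats cubic
fourfolds and uses only Section~\ref{secconics}.

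\section{The conic fibration}\label{secconics}

Let $Y$ be smooth projective of dimension $n$, put $\omega=\omega_Y$, and let
$\cA\subset\Db(Y)$ be admissible. Set $\cB={}^\perp\cA$. Serre duality gives
$\cA^\perp=\cB\otimes\omega$. The left and right projections $L,R$ onto $\cA$
fit into triangles
\begin{equation}\label{projections}
 B(E)\to E\to L(E),\qquad R(E)\to E\to B'(E),
\end{equation}
with $B(E)\in\cB$ and $B'(E)\in\cA^\perp$. They are induced by triangles of
kernels on $Y\times Y$ \cite[Theorem~7.1]{KuzBase}. Each of $\cA$, $\cB$ and
$\cA^\perp$ has a classical generator, obtained by projecting one of
$\Db(Y)$. Tensor products and $\sHom$ of complexes are derived, and $k(y)$ is
the residue field of a closed point.

\subsection{The Calabi--Yau structure as a connection}

Suppose that $\cA$ is $k$-Calabi--Yau. Serre duality on $Y$ and on $\cA$
gives $L(E)\simeq R(E\otimes\omega)[n-k]$. The composite
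\[
 \theta_E:E\longrightarrow L(E)\simeq R(E\otimes\omega)[n-k]
 \longrightarrow E\otimes\omega[n-k]
\]
comes from a Hochschild class
$\theta\in\Ext^{n-k}_{Y\times Y}(\cO_\Delta,\Delta_*\omega)$; compare
\cite{KuzCY}. Put $J(E)=\operatorname{Cone}(\theta_E)[-1]$. The octahedral
axiom gives a triangle
\begin{equation}\label{octahedron}
 B(E)\longrightarrow J(E)\longrightarrow B'(E\otimes\omega).
\end{equation}

\begin{lemma}\label{theta}
We have $\theta_E=0$ for $E\in\cB$. For $0\ne A\in\cA$ we have
$J(A)\in\cA^\perp$ and $\theta_A\neq0$.
\end{lemma}
\begin{proof}
The first assertion follows from $L(E)=0$, and the second from $B(A)=0$ and
\eqref{octahedron}. If $\theta_A$ vanished, $A$ would be a summand of $J(A)$
and so would be orthogonal to itself.
\end{proof}

For the rest of the section assume $k=n-1\geq1$. Then $\theta$ is the class
of an extension of $\cO_\Delta$ by $\Delta_*\omega$, and $J$ is exact on
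coherent sheaves. The universal Atiyah class splits the local-to-global
sequence for $\Ext^1(\cO_\Delta,\Delta_*\omega)$. Hence
\[
 \theta_E=(\id_E\otimes\xi)\circ\operatorname{at}(E)+\id_E\otimes\kappa,
 \qquad \xi:\Omega^1_Y\to\omega,\quad \kappa\in H^1(Y,\omega).
\]
Write $\xi(\gamma)=\gamma\wedge\sigma$ with $\sigma\in H^0(Y,\Omega_Y^{n-1})$.

Represent $\kappa$ by a cocycle $(\kappa_{ij})$ on an affine cover. A
\emph{$\theta$-connection} on a coherent sheaf $F$ is a collection of
$\C$-linear maps $\nabla_i:F\to F\otimes\omega$ on the members of the cover
such that
\[
 \nabla_i(fs)=f\nabla_i s+s\otimes\xi(df),\qquad
 \nabla_i-\nabla_j=\id_F\otimes\kappa_{ij}.
\]
With the appropriate sign convention for the cocycle, this is a splitting of
$J(F)\to F$. By Lemma~\ref{theta} and exactness of $J$, \emph{every cohomology
sheaf of an object of $\cB$ has a $\theta$-connection}.

\begin{lemma}\label{nonzero}
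The form $\sigma$ is nonzero.
\end{lemma}
\begin{proof}
Otherwise $\theta=\kappa\neq0$. The trace of $\id_F\otimes\kappa$ is
$\rk(F)\kappa$, so a generator of $\cB$ has torsion cohomology sheaves. Then
$k(y)\in\cA$ for general $y$. But $\id_{k(y)}\otimes\kappa=0$, which
contradicts Lemma~\ref{theta}.
\end{proof}

Thus $\xi\in H^0(Y,T_Y\otimes\omega)$ defines a foliation by curves.

\begin{lemma}\label{depth}
Let $F$ have a $\theta$-connection, and let $\sigma(y)\neq0$. Then $F$ has no
nonzero subsheaf supported at $y$. If $\Ext^1(k(y),F)\neq0$, the formal leaf
through $y$ is a branch of an algebraic curve.
\end{lemma}
\begin{proof}
Trivialize $\omega$ near $y$ and choose formal coordinates
$x_1,\ldots,x_{n-1},t$ in which $\xi=\partial_t$. Taking horizontal sections
gives
\[
 \widehat F_y\simeq F_0\otimes_{\C[[x]]}\C[[x,t]],\qquad
 F_0=\widehat F_y/t\widehat F_y.
\]
So $t$ is a nonzerodivisor on $\widehat F_y$, which proves the first claim.
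Under the second hypothesis $\widehat F_y$ has depth one, and $F_0$ has depth
zero. Hence $(x_1,\ldots,x_{n-1})$ is an associated prime of $\widehat F_y$.
The associated primes of $\widehat F_y$ are the formal branches of the
associated subvarieties of $F$ through $y$.
\end{proof}

\subsection{Rationality of the leaves}

\begin{proposition}[The conic fibration]\label{conics}
Let $\cA\subset\Db(Y)$ be $(n-1)$-Calabi--Yau, with $n\geq2$. There are a dense
open subset $Y^\circ\subset Y$ and a smooth proper morphism
$\pi:Y^\circ\to U$ with connected fibres of dimension one such that
$\sigma|_{Y^\circ}$ is the pullback of a nowhere vanishing form on $U$. For
any such morphism, every fibre $C$ is isomorphic to $\PP^1$, and there is an
integer $a$, independent of $C$, with
\begin{equation}\label{three}
 \cO_C(a-1)\in\cA^\perp,\qquad \cO_C(a)\in\cA,\qquad \cO_C(a+1)\in\cB.
\end{equation}
In particular, for $y\in C$,
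\begin{equation}\label{points}
 R(k(y))\simeq\cO_C(a),\qquad L(k(y))\simeq\cO_C(a)[1].
\end{equation}
\end{proposition}
\begin{proof}
Let $\sigma(y)\neq0$. Then $J(k(y))=\cO_\zeta$, where $\zeta$ is the subscheme
of length two at $y$ tangent to the foliation. Take cohomology in
\eqref{octahedron} for $E=k(y)$. The map from $\cO_\zeta$ to
$\cH^0(B'(k(y)\otimes\omega))$ is zero by Lemma~\ref{depth}. We obtain
\begin{equation}\label{hecke}
 0\longrightarrow F\otimes\omega\longrightarrow G\longrightarrow\cO_\zeta
 \longrightarrow0,
\end{equation}
where $F$ and $G$ are cohomology sheaves of objects of $\cB$.

\emph{Algebraicity.}
Since $\Hom(k(y),G)=0$, sequence \eqref{hecke} gives
$\Ext^1(k(y),F)\neq0$. By Lemma~\ref{depth}, the leaf through every such $y$
is algebraic. The foliation is therefore induced by a rational map
\cite[Lemma~3.2]{AD}. Resolve this map by a birational morphism
$\mu:\widetilde Y\to Y$ and a morphism $\pi:\widetilde Y\to Z$ with connected
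fibres, where $\widetilde Y$ and $Z$ are smooth projective and $\dim Z=n-1$.

Over the open set of regular values, $\mu^*\sigma$ is a section of
$\pi^*\omega_Z$, and so it is the pullback of a form $\sigma_Z$. Its
restriction to any divisor dominating $Z$ is nonzero. Its restriction to a
$\mu$-exceptional divisor is zero, because the image of that divisor has
dimension at most $n-2$. Thus the exceptional locus of $\mu$, which has pure
codimension one, does not dominate $Z$. Shrinking $Z$ gives $\pi:Y^\circ\to U$.

\emph{The genus.}
Take any $\pi$ as in the statement, a fibre $C$ of genus $g$, and $y\in C$.
The form $\sigma$ identifies $\omega|_{Y^\circ}$ with $\omega_{Y^\circ/U}$,
and $\xi\circ d$ with the relative differential. A $\theta$-connection on a
coherent $\cO_C$-module $V$ therefore consists of ordinary local connections
whose differences are the fixed forms $\kappa_{ij}|_C$. So $V$ is locally
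free, and taking determinants gives
\begin{equation}\label{slope}
 \deg V=b\rk V
\end{equation}
for a constant $b\in\C$ independent of $V$.

Near $C$, the ideal of $C$ is generated by a regular sequence pulled back
from $U$. The operators $\nabla_i$ commute with these functions. If a sheaf
$H$ has a $\theta$-connection, the Koszul complex therefore induces one on
each $\sExt^j(\cO_C,H)$ and each $\mathcal Tor_j(\cO_C,H)$. All these sheaves
are vector bundles on $C$ satisfying \eqref{slope}.

Apply $\sHom(\cO_C,-)$ to \eqref{hecke}, noting that $\zeta\subset C$. The
connecting map from $\cO_\zeta$ to the vector bundle
$\sExt^1(\cO_C,F)\otimes\omega$ vanishes. Hence there is an exact sequence
\[
 0\longrightarrow F_C\otimes\omega_C\longrightarrow G_C\longrightarrow
 \cO_\zeta\longrightarrow0
\]
in which $F_C$ and $G_C$ are vector bundles of the same rank $r\geq1$. By
\eqref{slope} they have the same degree. Thus $r(2g-2)+2=0$. It follows that
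$g=0$, $r=1$, and $b=\deg G_C\in\Z$.

\emph{The decomposition on a fibre.}
A direct summand inherits a $\theta$-connection. Every bundle on $C$ with a
$\theta$-connection is thus a sum of copies of $\cO_C(b)$. Consequently the
derived restriction to $C$ of any object of $\cB$ lies in
$\langle\cO_C(b)\rangle\subset\Db(C)$. With $a=b-1$ we get
$\cO_C(a)\in\cB^\perp=\cA$.

The sheaf $J(\cO_C(a))$ is an $\cO_C$-module, since $\xi\circ d$ kills the
equations of $C$. By Lemma~\ref{theta} it is a nonsplit extension of
$\cO_C(a)$ by $\cO_C(a-2)$ and belongs to $\cA^\perp$. It is therefore
$\cO_C(a-1)^{\oplus2}$, and \eqref{three} follows from
$\cB=\cA^\perp\otimes\omega^{-1}$. The sequences
$0\to\cO_C(j-1)\to\cO_C(j)\to k(y)\to0$ give \eqref{points}. Finally, the
Euler characteristic of $R(k(y))$ does not depend on $y$, so $a$ is constant.
\end{proof}

The form $\sigma_Z$ is holomorphic on $Z$, because its pullback is holomorphic.
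Hence $Z$ is not uniruled, and $\pi$ is the maximal rationally connected
fibration of $Y$. In particular, its general fibres do not depend on $\cA$.

\begin{corollary}\label{numerical}
Under the hypotheses of Proposition~\ref{conics}, $\cA$ is not an orthogonal
direct sum of two nonzero subcategories. There are classes $v,w\in K_0(\cA)$
with $\chi(v,v)=0$ and $\chi(w,v)=2$.
\end{corollary}
\begin{proof}
Two nonzero orthogonal summands would both be $(n-1)$-Calabi--Yau. Each would
contain a line bundle on the same general fibre, and two such bundles admit a
nonzero morphism in one direction. For the second assertion take
$v=[\cO_C(a)]$ and $w=[L(\omega)]-[L(\cO_Y)]$. Distinct fibres are disjoint, so
$\chi(v,v)=0$. Adjunction gives $\chi(w,v)=(a+3)-(a+1)=2$.
\end{proof}

\section{Acyclic sheaves on the discriminant}\label{secacyclic}

In this section and the next, $n=3$ and $\cA$ is $2$-Calabi--Yau. Let $S$ be
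the minimal model of the surface $Z$, so that $\omega_S$ is nef. Pullback to a
smooth blow-up of $Y$ is fully faithful. We may thus assume that the maximal
rationally connected fibration is a morphism $\pi:Y\to S$, and apply
Section~\ref{secconics} on this model. Then $\sigma=\pi^*\sigma_S$ with
$0\ne\sigma_S\in H^0(S,\omega_S)$. By \cite[Theorem~7.1]{Kollar} and duality,
\begin{equation}\label{directimages}
 R\pi_*\cO_Y\simeq\cO_S,\qquad R\pi_*\omega[1]\simeq\omega_S.
\end{equation}

Fix a reduced curve $W\subset S$ containing the critical values of $\pi$ and
the zeros of $\sigma_S$. Put $U=S\setminus W$, $Y_U=\pi^{-1}(U)$, and
$Y_W=\pi^{-1}(W)$. Proposition~\ref{conics} applies to $Y_U\to U$. By
\eqref{three}, objects of $\cA$ restrict on each of its fibres to
$\langle\cO_C(a)\rangle$, and objects of $\cA^\perp$ restrict to
$\langle\cO_C(a-1)\rangle$. Base change shows that
\[
 \cK(A,E)=R\pi_*\sHom(A,E)\qquad(A\in\cA,\ E\in\cA^\perp)
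\]
is supported on $W$. These complexes all vanish if and only if $\cA$ is
\emph{$S$-linear}, that is, stable under tensoring with $\pi^*\Db(S)$.

\subsection{Twists of multidegree zero}

A line bundle on the thickening $mW$ lies in the connected algebraic group
$\Pic^0(mW)$ exactly when it has degree zero on each component of $W$
\cite[Section~9.2]{BLR}. Call a coherent $\cO_{mW}$-module $F$
\emph{totally acyclic} if
\[
 H^*(F\otimes M)=0\qquad\text{for all }M\in\Pic^0(mW).
\]
Line bundles extend to further thickenings of a curve, so the condition does
not depend on $m$. A nonzero totally acyclic sheaf has no sections and is
therefore pure of dimension one.

The next argument adapts the $\Pic^0$-invariance of semiorthogonal
decompositions \cite{KO}. The use of line bundles which exist only near a
curve follows an idea of Pirozhkov \cite{Pir}.

\begin{proposition}\label{rigidity}
For $A\in\cA$ and $E\in\cA^\perp$, every cohomology sheaf of $\cK(A,E)$ is
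totally acyclic.
\end{proposition}
\begin{proof}
Let $\iota:W\to S$ be the inclusion of topological spaces. Let $P^0$ be the
group of invertible $\iota^{-1}\cO_S$-modules of multidegree zero. It surjects
onto every $\Pic^0(mW)$, since sheaves of abelian groups on $W$ have no $H^2$.
For $M\in P^0$, the $\cO_S$-module $\iota_*M$ and its pullback to $Y$ are flat.
Denote tensoring with them by $N\mapsto N_M$. We apply this only to complexes
with quasi-coherent cohomology supported on $W$ or $Y_W$. For such a complex,
$N_M$ is isomorphic to $N$ locally over $S$. Hence the operation preserves
quasi-coherence and commutes with $R\pi_*$. Also
$(N_M)_{M'}\simeq N_{M\otimes M'}$.

Choose generators $G$ of $\cA$ and $G'$ of $\cA^\perp$, and set
\[
 \Omega=\{M\in P^0:R\Gamma(S,\cK(G,G')_M)=0\}.
\]
Represent $\cK(G,G')$ by a bounded complex of coherent sheaves on some $mW$.
By semicontinuity, $\Omega$ is the preimage of an open subset of
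$\Pic^0(mW)$. This subset contains the identity by semiorthogonality. We claim
that $\Omega$ is closed under products.

Put $\mathcal N=\{N\in\Dqc(Y):\Hom^*(G,N)=0\}$. Since $G\oplus G'$ generates
$\Dqc(Y)$, this is the localizing subcategory generated by $G'$. Write
$\underline\Gamma$ for derived local cohomology along $Y_W$. The functor
\[
 N\longmapsto R\Hom\bigl(G,(\underline\Gamma N)_M\bigr)
\]
is exact and commutes with direct sums. Its value on $G'$ is
$R\Gamma(S,\cK(G,G')_M)$, because $\cK(G,G')$ is already supported on $W$.
Thus $M\in\Omega$ if and only if $(\underline\Gamma G')_M\in\mathcal N$, and
in that case $(\underline\Gamma N)_M\in\mathcal N$ for every $N\in\mathcal N$.
Given $M,M'\in\Omega$, apply the last statement for $M'$ to
$N=(\underline\Gamma G')_M$. It gives
$(\underline\Gamma G')_{M\otimes M'}\in\mathcal N$, which proves the claim.

Every element of a connected algebraic group is a product of two elements of
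a given nonempty open subset. Hence $\Omega=P^0$. Passing to cones and
summands gives $R\Gamma(S,\cK(A,E)_M)=0$ for all $A$, $E$ and $M$. The
hypercohomology spectral sequence degenerates because $\dim W=1$, so the
vanishing holds for each cohomology sheaf.
\end{proof}

\subsection{Supports and discriminants}

Let $F$ be an $\cO_{mW}$-module of pure dimension one, and let $W_0$ be a
component of its support. Choose a smooth affine open subset $V\subset W_0$
which meets no other component of $W$. The corresponding open subscheme
$V_m\subset mW$ admits a retraction $\rho:V_m\to V$, and $\rho$ is finite and
flat. The sheaf $\rho_*F$ is a vector bundle of some rank $e>0$.

An isomorphism
\begin{equation}\label{selfdual}
 F\xrightarrow{\sim}\sExt^1_S(F,\omega_S)=\sHom_{mW}(F,\omega_{mW})
\end{equation}
induces, by duality for $\rho$, a perfect pairing
$\rho_*F\otimes\rho_*F\to\omega_V$. If $e$ is even, the determinant of this
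pairing is a well-defined element of $\C(W_0)^\times/(\C(W_0)^\times)^2$. We
call it the \emph{discriminant} along $W_0$.

\begin{lemma}\label{szego}
If $F$ is totally acyclic, then $W_0$ is rational. If moreover $F$ carries an
isomorphism \eqref{selfdual} and $e$ is even, the discriminant along $W_0$ is
trivial.
\end{lemma}
\begin{proof}
We use the Szeg\H o kernel of $F$; see \cite{Fay} for the classical case.
Shrink $V$ so that $\rho_*F$ is trivial and $V$ has an \'etale coordinate $t$.
For $x\in V$, the divisor $\Gamma_x=\rho^*(x)$ is Cartier on $mW$. It has degree
one on $W_0$ and degree zero on the other components.

Since $F$ is acyclic, taking the polar part identifies $H^0(F(\Gamma_{x'}))$
with $\C^e$. Let $\mathsf S(x,x')$ be the matrix whose columns are the values
at $x$ of the resulting basis of sections. The construction can be made over
$mW\times V$, using the graph of $\rho$ as a relative divisor. Hence
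$\mathsf S$ is regular on $V\times V$ off the diagonal, and its polar part
along the diagonal is $\id/(t(x)-t(x'))$. For $x\neq x'$,
\[
 \ker\mathsf S(x,x')=H^0\bigl(F(\Gamma_{x'}-\Gamma_x)\bigr)=0
\]
by total acyclicity. The divisor of $\det\mathsf S$ on $V\times V$ is therefore
$-e\Delta$.

Let $\overline V$ be the smooth completion of $V$. On
$\overline V\times\overline V$, the divisor $e\Delta$ is linearly equivalent to
a combination of fibres of the two projections. It thus acts by zero on
$H^1(\overline V,\mathbb Q)$, and so $\overline V\simeq\PP^1$.

We may now take $t$ to be an affine coordinate on $\PP^1$. The function
$(t(x)-t(x'))^e\det\mathsf S$ is a unit on $V\times V$ and equals one on the
diagonal. A unit on $V\times V$ is a product of units from the two factors, so
\begin{equation}\label{detszego}
 \det\mathsf S(x,x')=\frac{f(x)}{f(x')\,(t(x)-t(x'))^e}
\end{equation}
for a unit $f$ on $V$.

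Write the pairing on $\rho_*F$ as $\mathsf B\,dt$. Pairing a section of
$F(\Gamma_x)$ with a section of $F(\Gamma_{x'})$ gives a section of
$\omega_{mW}(\Gamma_x+\Gamma_{x'})$, whose two residues sum to zero. In matrix
form this says
\[
 \mathsf B(x)\mathsf S(x,x')=-\mathsf S(x',x)^{\mathsf T}\mathsf B(x').
\]
Taking determinants and using \eqref{detszego}, we find that
$f^2\det\mathsf B$ is constant. Hence $\det\mathsf B$ is a square.
\end{proof}

\section{The twisted surface}\label{secproof}

We retain the notation of Section~\ref{secacyclic}.

\subsection{The canonical bundle of the base}

By \eqref{directimages}, the form $\sigma_S$ corresponds to a class
$\tau\in H^1(Y,\omega)$. Let
\[
 0\longrightarrow\omega\longrightarrow\cE\longrightarrow\cO_Y\longrightarrow0
\]
be the associated extension. It is nonsplit on each fibre $C$ over $U$, and so
$\cE|_C\simeq\cO_C(-1)^{\oplus2}$.

\begin{lemma}\label{tensorE}
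We have $A\otimes\cE\in\cA^\perp$ for every $A\in\cA$.
\end{lemma}
\begin{proof}
The morphisms
\[
 u_A=R(\id_A\otimes\tau):A\longrightarrow R(A\otimes\omega)[1]\simeq A
\]
are natural and commute with shifts. The cone of $u_A$ is $R(A\otimes\cE)[1]$,
so we must show that $u_A$ is invertible. For a generator $G$, the element
$u_G$ is central in the finite-dimensional algebra $\Ext^*(G,G)$. Two distinct
eigenvalues would give an orthogonal decomposition of $\cA$, which
Corollary~\ref{numerical} excludes. Thus either $u$ is invertible on every
object or it is nilpotent on every object. It is invertible on $\cO_C(a)$ by
\eqref{three}.
\end{proof}

Let $\mathcal D_a\subset\Db(Y_U)$ consist of the complexes whose derived
restriction to every fibre lies in $\langle\cO_C(a)\rangle$. Let
$\beta\in\Br(U)$ be the class of the Severi--Brauer scheme $Y_U\to U$, and put
$\alpha=a\beta$. Then $\mathcal D_a\simeq\Db(U,\alpha)$ by \cite{Ber}.

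\begin{lemma}\label{quotient}
Restriction induces an equivalence $\cA/\cA_W\simeq\mathcal D_a$. If
$E\in\Db(Y)$ restricts to an object of $\mathcal D_a$, then $E\to L(E)$ is an
isomorphism on $Y_U$.
\end{lemma}
\begin{proof}
Let $y$ lie on a fibre $C$ over $U$. By \eqref{points}, every $E\in\Db(Y)$
satisfies
\[
 \Hom^*(L(E),k(y))=\Hom^*(E,\cO_C(a)),\qquad
 \Hom^*(k(y),R(E))=\Hom^*(\cO_C(a)[1],E).
\]
If $E|_{Y_U}\in\mathcal D_a$, the first space maps isomorphically to
$\Hom^*(E,k(y))$. This proves the second assertion. It also proves essential
surjectivity, since every object of $\Db(Y_U)$ extends to $Y$.

The second formula shows that $R$ preserves the property of being supported on
$Y_W$. A morphism from an object of $\cA$ to a complex supported on $Y_W$
therefore factors through $\cA_W$. By the usual criterion for Verdier
quotients, $\cA/\cA_W\to\Db(Y_U)$ is fully faithful.
\end{proof}

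Define
\[
 \mathcal V=\begin{cases}
 \omega^{-a/2}&\text{if $a$ is even},\\
 \cE\otimes\omega^{-(a+1)/2}&\text{if $a$ is odd},
 \end{cases}
 \qquad A_0=L(\mathcal V).
\]
By Lemma~\ref{quotient}, $A_0$ agrees with $\mathcal V$ on $Y_U$. In particular
it has nonzero rank.

\begin{proposition}\label{Ktrivial}
The form $\sigma_S$ has no zeros. Hence $S$ is a K3 or abelian surface.
\end{proposition}
\begin{proof}
Suppose that its divisor $D$ is nonzero. By \eqref{directimages},
$R\pi_*\cE\simeq\omega_S|_D[-1]$. Since $\rk A_0\neq0$, the trace splits $\cO_Y$
off $\sEnd(A_0)$. So $R\pi_*\cE$ is a direct summand of
$\cK(A_0,A_0\otimes\cE)$. Lemma~\ref{tensorE} and Proposition~\ref{rigidity}
show that $\omega_S|_D$ is totally acyclic.

Choose $m$ with $D\subset mW$. As $\omega_S$ is nef, some sum $\Gamma$ of
divisors of the form $\Gamma_x$ on $mW$ has the same degree as $\omega_S$ on
every component. Then $M=\cO(\Gamma)\otimes\omega_S^{-1}$ lies in
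$\Pic^0(mW)$. But $\omega_S|_D\otimes M=\cO_D(\Gamma)$ has a nonzero section,
a contradiction.
\end{proof}

From now on $W$ can be any curve containing the critical values of $\pi$. We
trivialize $\omega_S$ by $\sigma_S$.

\subsection{The trace form and the Brauer class}

For $A\in\cA$, put $\Lambda_A=R\pi_*\sEnd(A)$. Composition followed by the
trace gives a symmetric pairing
\begin{equation}\label{traceform}
 \Lambda_A\otimes\Lambda_A\longrightarrow\Lambda_A
 \xrightarrow{\ \operatorname{tr}\ }R\pi_*\cO_Y=\cO_S.
\end{equation}
Grothendieck duality identifies $\Lambda_A^\vee$ with
$R\pi_*(\sEnd(A)\otimes\omega)[1]$. Under this identification, the adjoint of
\eqref{traceform} is multiplication by $\tau$. Therefore
\begin{equation}\label{cone}
 \operatorname{Cone}(\Lambda_A\to\Lambda_A^\vee)\simeq\cK(A,A\otimes\cE)[1].
\end{equation}

We need the following form of the residue map for Witt groups
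\cite{Balmer,BW}. The cone $\cK$ of a symmetric morphism
$\Lambda\to\Lambda^\vee$ of perfect complexes carries a self-duality
$\cK\simeq\cK^\vee[1]$. Suppose that the base is a discrete valuation ring
containing $1/2$ and that the morphism is generically invertible. Then
$H^0(\cK)$ is a finite-length module with a symmetric linking form, and its
Witt class depends only on the generic form. In particular, if the generic
complex is a vector space in degree zero, this class is that of
$\Lambda_0^\vee/\Lambda_0$ for any integral lattice $\Lambda_0$ in that space.

\begin{proposition}\label{unramified}
The class $\alpha$ extends to $\Br(S)$.
\end{proposition}
\begin{proof}
We may assume that $a$ is odd. The generic fibre of $\Lambda_{A_0}$ is then the
quaternion algebra $Q$ of the generic conic, and \eqref{traceform} is the form
$\operatorname{Trd}(xy)$. Let $\cK$ be the cone \eqref{cone} for $A_0$. Its
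cohomology sheaves are totally acyclic, and hence pure of dimension one when
nonzero. The self-duality of $\cK$ thus induces an isomorphism
\eqref{selfdual} on $F=\cH^0(\cK)$.

Suppose that $Q$ ramifies along a component $W_0$ of $W$. Then
$Q\simeq(u,\varpi)$, where $\varpi$ is a uniformizer of $\cO_{S,W_0}$ and $u$ is
a unit whose residue $\bar u\in\C(W_0)$ is not a square. In the standard basis,
the trace form is
\[
 \langle2,\,2u,\,2\varpi,\,-2u\varpi\rangle.
\]
At the generic point of $W_0$, the linking form on $F$ is therefore Witt
equivalent to a scalar multiple of $\langle1,-\bar u\rangle$ on $\C(W_0)^2$.

Extend the retraction $\rho$ to a coefficient field of
$\widehat\cO_{S,W_0}$. Restriction of scalars to this field is exact and
compatible with duality, so it preserves Witt equivalence. Metabolic forms over
$\C(W_0)$ have even rank and square determinant. Thus $\rho_*F$ has even rank
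and discriminant $\bar u$; in particular it is nonzero. This contradicts
Lemma~\ref{szego}. Hence $\alpha$ is unramified in codimension one, and it
extends by purity for the Brauer group.
\end{proof}

\subsection{The linear case}

\begin{proposition}\label{linear}
If $\cA$ is $S$-linear, then $\cA\simeq\Db(S,\alpha)$.
\end{proposition}
\begin{proof}
Choose a generator $G$ of $\cA$. After adding copies of $A_0$, we may assume
$\rk G\neq0$. Regard $\Lambda=\Lambda_G$ as a sheaf of dg algebras on $S$.
Linearity and Morita theory give $\cA\simeq\operatorname{Perf}(S,\Lambda)$.
Linearity also makes \eqref{cone} vanish, so the trace form on $\Lambda$ is
perfect. We show that $\Lambda$ is a derived Azumaya algebra.

\emph{The fibres are semisimple.}
Let $z\in S$ be a closed point, and choose $y\in Y$ over $z$. The graded algebra
$\Lambda_z=H^*(\Lambda\otimes k(z))$ acts on $H^*(G\otimes k(y))$. Its trace
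form is the supertrace form of this representation. The Jacobson radical is a
graded nilpotent ideal, so it lies in the kernel of the form and must be zero.
Consequently
\[
 \Lambda_z\simeq\prod_{i=1}^{\ell(z)}\End(V_i)
\]
for nonzero graded vector spaces $V_i$. On the $i$th factor the form is
$m_i\str(xy)$ with $m_i\neq0$. For $z\in U$ we have $\ell(z)=1$,
$V_1=H^*(G\otimes k(y))$, and $m_1=1$.

\emph{There is one factor.}
The perfect form makes $\Lambda$ a symmetric Frobenius algebra object of
$\Db(S)$. Let $p:\Lambda\to\Lambda$ be the morphism which inserts its argument
between the two factors of the copairing $\cO_S\to\Lambda\otimes\Lambda$ and
multiplies. As in any symmetric Frobenius algebra, $p$ takes central values.
On the $i$th factor of $\Lambda_z$, a computation with matrix units gives
\[
 p(x)=m_i^{-1}\str(x)\id_{V_i}.
\]

The element $p(1)\in\End(G)$ is central in $\Ext^*(G,G)$. By
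Corollary~\ref{numerical} it has a single eigenvalue, and a fibre over $U$ shows
that this eigenvalue is $\rk G$. Hence $m_i^{-1}\str(\id_{V_i})=\rk G\neq0$ for
all $z$ and $i$. On every fibre, $p/\rk G$ is therefore a projector onto the
span of the elements $\id_{V_i}$.

The algebra $\End_{\Db(S)}(\Lambda)$ is finite-dimensional. So we can write
$\Lambda=\Lambda'\oplus\Lambda''$ with $p$ invertible on $\Lambda'$ and
nilpotent on $\Lambda''$. The derived fibre of $\Lambda'$ at $z$ is
$\C^{\ell(z)}$, in degree zero. Thus $\Lambda'$ is a vector bundle, and
$\ell(z)=1$ everywhere.

It follows that $\Lambda$ has full support and that
$\Lambda\otimes\Lambda^{\mathrm{op}}\to\sEnd(\Lambda)$ is an isomorphism, as
both properties can be checked on fibres. Hence $\Lambda$ is a derived Azumaya
algebra. By To\"en \cite{Toen}, such algebras are classified up to Morita
equivalence by
$H^1_{\mathrm{\acute et}}(S,\Z)\times H^2_{\mathrm{\acute et}}(S,\mathbb G_m)$,
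and their module categories are the corresponding twisted derived categories.
The first group vanishes because $S$ is normal. The class in the second group
is determined at the generic point, where it is $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Propositions~\ref{conics}, \ref{Ktrivial} and~\ref{unramified} give $\pi$, $S$
and $\alpha$. Lemma~\ref{quotient} proves (1). Under the hypothesis of (2),
choose $W$ with no rational component, covering isolated critical values by
smooth curves of positive genus. Proposition~\ref{rigidity} and
Lemma~\ref{szego} force every $\cK(A,E)$ to vanish. Thus $\cA$ is $S$-linear,
and Proposition~\ref{linear} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{birational}]
The irregularities of $Y$ and $S$ agree, and an abelian surface contains no
rational curve. Theorem~\ref{main} therefore gives one implication in each
assertion. Conversely, a conic bundle over $S$ has a smooth projective model
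mapping to $S$, and its derived category contains $\Db(S)$ by
\eqref{directimages}. A class of order two on a smooth projective surface has
index two \cite{deJong}. It is represented by a quaternion Azumaya algebra,
since maximal orders on a smooth surface are locally free. The associated
Severi--Brauer threefold has $\Db(S,\alpha)$ as an admissible subcategory
\cite{Ber}.
\end{proof}

\begin{remark}[The remaining K3 case]
Suppose that $S$ is a K3 surface, that the critical values contain a rational
curve, and that $\cA$ is not $S$-linear. For an arbitrary $\cA$ we then obtain
the equivalence of Theorem~\ref{main}(1), but we do not prove that
$\cA\simeq\Db(S,\alpha)$. This does not affect Corollary~\ref{birational} or
the results of the next section.
\end{remark}

\section{Cubic fourfolds}\label{seccubic}

\subsection{The geometric dimension}

We use the following theorem
\cite[Theorem~29.2 and Proposition~33.1]{BLMNPS}. Let $v\in N(X)$ be primitive
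and isotropic. For a generic stability condition, the moduli space of stable
objects of class $v$ is a projective K3 surface $S$. A twisted universal family
induces an equivalence $\Db(S,\alpha)\simeq\Ku(X)$ which sends the class of a
point to $v$.

\begin{lemma}\label{order}
If $\delta(X)$ is finite, then $\Ku(X)\simeq\Db(S,\alpha)$ for a K3 surface $S$
and a class $\alpha$ killed by $\delta(X)$.
\end{lemma}
\begin{proof}
Choose $v,w$ attaining $\delta(X)$. Minimality forces $v$ to be primitive. Under
the equivalence attached to $v$, an object of class $w$ becomes an
$\alpha$-twisted perfect complex of rank $\chi(w,v)=\delta(X)$. Its determinant
trivializes $\delta(X)\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cubic}]
Suppose that $\cA=\Ku(X)$ is admissible in $\Db(Y)$, with $\dim Y=n$. The class
$\theta\in\Ext^{n-2}(\cO_\Delta,\Delta_*\omega)$ is nonzero by
Lemma~\ref{theta}, so $n\geq2$.

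If $n=2$, then $\theta$ is a nonzero section of $\omega$ which annihilates
$\cB$. Hence $k(y)\in\cA$ for general $y$, as in \cite{KO}. The classes
$v=[k(y)]$ and $w=[L(\cO_Y)]$ give $\delta(X)=1$. If $n=3$,
Corollary~\ref{numerical} gives $\delta(X)\leq2$. This proves
$\gdim\Ku(X)\geq\min\{\delta(X)+1,4\}$.

If $\delta(X)=1$, Lemma~\ref{order} identifies $\Ku(X)$ with the derived
category of a K3 surface. If $\delta(X)=2$, it gives
$\Ku(X)\simeq\Db(S,\alpha)$ with $2\alpha=0$. Every such category embeds in a
threefold, as in the proof of Corollary~\ref{birational}. Finally, $X$ itself
gives the upper bound four. Both assertions follow.
\end{proof}

\subsection{Hassett divisors}

\begin{proof}[Proof of Corollary~\ref{hassett}]
An even lattice of signature $(2,1)$ which contains $A_2$ is determined by its
determinant $-e$; denote it by $N_e$. Indeed, $A_2$ has no proper even
overlattice, so it is primitive. Up to sign and addition of elements of $A_2$,
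a third basis vector $q$ has two possible pairings with $A_2$. They give
determinants $3q^2$ and $3q^2-2$, respectively, and $e$ determines both the
case and $q^2$.

For very general $X\in\mathcal C_d$, the lattice $(N(X),-\chi)$ is $N_d$. By
\cite{Hassett} and \cite[Theorem~3.1]{AT}, for $e>6$ the lattice $N_e$ contains
a hyperbolic plane if and only if $e$ is admissible. The same holds for the
admissible values $e=2,6$. In fact, in $\Z^3$ with quadratic form $2xy+ez^2$,
the vector $(1,1,0)$ spans a copy of $A_2$ together with $(1,0,1)$ for $e=2$,
and together with $(2,-1,1)$ for $e=6$. In particular, $\delta(X)=1$ exactly
when $d$ is admissible.

Suppose that $\delta(X)=2$, and let $v$ be an isotropic vector attaining this
value. All its pairings are even. Hence $N_d+\Z v/2$ is an even overlattice of
index two. It contains $A_2$, and it contains a hyperbolic plane because $v/2$
pairs to one with some vector. It is therefore $N_{d/4}$, and $d/4$ is
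admissible.

Conversely, let $e=d/4$ be admissible. Then $N_d\simeq A_2+2N_e$. Choose an
isotropic $u\in N_e$ with $u\cdot N_e=\Z$. Over the $2$-adic integers, $N_e$ is
the orthogonal sum of $A_2$ and an even lattice of rank one. So $u$ pairs oddly
with some vector of $A_2$, and $u\cdot N_d=\Z$. The isotropic vector
$2u\in N_d$ now gives $\delta(X)\leq2$. Equality holds because $d$ is divisible
by four and so is not admissible. Theorem~\ref{cubic} completes the proof.
\end{proof}

\end{document}
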